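\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\Ok}{\mathscr{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[A Shapiro--Shields theorem in strictly pseudoconvex domains]
{A Shapiro--Shields theorem for $L^p$-extension from subvarieties of a strictly pseudoconvex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\C^N$ be strictly pseudoconvex and let $1<p<\infty$. We prove that a sequence in $D$ is interpolating for $H^p$, or for a weighted Bergman space, as soon as it is dual bounded, and that there is then a bounded linear extension operator. For the ball this answers two questions of Amar. More generally, $L^p$-extension from an arbitrary, possibly non-reduced, subvariety carrying a Carleson measure can be tested on one connected component at a time. We also obtain a version of Seip's density theorem in the ball.
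\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $D=\{\rho<0\}\subset\C^N$ be a bounded strictly pseudoconvex domain with smooth boundary, and put $\delta=-\rho$. Throughout the paper $1<p<\infty$, $r\ge-1$, and
$$
s=N+1+r .
$$
For $r>-1$ let $A^p_r$ be the space of $\Phi\in\Ok(D)$ such that $\|\Phi\|^p=\int_D\delta^r|\Phi|^pdV$ is finite, and let $A^p_{-1}$ be the Hardy space $H^p$. Given a closed analytic subspace $X$ of $D$, with $\Ok_X=\Ok_D/\J$ and underlying set $Z$, one asks whether each holomorphic function on $X$ of the appropriate size has an extension in $A^p_r$.

If $X$ continues across $\partial D$ as a transversal submanifold, the answer is yes, see \cite{Hen,Cum}. Andersson \cite{And} proved such a result, for $r>-1$, for non-reduced $X$ that are well behaved at $\partial D$, measuring functions on $X$ by a pointwise norm built from Noetherian operators. If nothing is assumed at the boundary, then $X$ may have infinitely many components and extension can fail. Already when $X$ is a reduced sequence of points, this is the problem of describing the interpolating sequences for $A^p_r$.

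An obvious necessary condition is that functions living on a single component extend with a uniform estimate. For sequences this is called dual boundedness, or uniform minimality. In the disc it is also sufficient. For $H^p$ it amounts to Carleson's condition \cite{Car}, and the sufficiency is the theorem of Shapiro and Shields \cite{SS}. For Bergman spaces it was proved by Schuster and Seip \cite{SchS}, following Seip's density theorem \cite{Seip}.

In the ball the interpolating sequences for $H^p$ depend on $p$, see \cite{AA}, and there is a gap between the known necessary and sufficient conditions, see, e.g., \cite{Be,Th,JMT}. Amar \cite{Am} asked whether dual boundedness in $H^p$ implies $H^p$-interpolation, and whether $H^p$-interpolation can always be done by a bounded linear operator. He proved that dual boundedness in $H^p$ gives linear interpolation in $H^q$ for $q<p$, see \cite{Am} and the account in \cite{Am2}. We show that no loss in the exponent is needed. For the different behaviour of the polydisc, see \cite{CD}.

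\smallskip
For $z\in D$ and $h\in\C^N$ put
$$
|h|_z^2=\frac{|h|^2}{\delta(z)}+\frac{|\la\partial\rho(z),h\ra|^2}{\delta(z)^2},
\qquad U(z)=\{\zeta;\ |\zeta-z|_z<c\},
$$
where $c>0$ is a small constant depending on $D$. If $X$ has dimension zero and $a\in Z$, we let $|\phi(a)|_X$ be the infimum of $\sup_{U(a)}|\Phi|$ over all $\Phi\in\Ok(U(a))$ that represent the germ of $\phi$ at $a$, and we put
\begin{equation}\label{norm0}
\|\phi\|_X^p=\sum_{a\in Z}\delta(a)^s|\phi(a)|_X^p .
\end{equation}
At a reduced point $|\phi(a)|_X=|\phi(a)|$, so this is the usual norm in the theory of interpolating sequences. Our main result is the following.

\begin{thm}\label{thmA}
Let $X$ be any closed analytic subspace of $D$ of dimension zero. The following conditions are equivalent.
\begin{itemize}
\item[(i)] There is a constant $C$ such that each $\phi\in\Ok(X)$ that is supported at a single point has an extension $\Phi$ with $\|\Phi\|\le C\|\phi\|_X$.
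\item[(ii)] Each $\phi\in\Ok(X)$ with $\|\phi\|_X<\infty$ has an extension in $A^p_r$.
\item[(iii)] Restriction maps $A^p_r$ boundedly onto $\{\phi;\ \|\phi\|_X<\infty\}$, and it has a bounded linear right inverse.
\end{itemize}
\end{thm}

We call $X$ interpolating when this holds. For $p=2$ and reduced $X$ the theorem says that a uniformly minimal sequence of normalized Szeg\H{o} or Bergman kernels is a Riesz sequence.

\smallskip
Now let $X$ be arbitrary. By a \emph{pointwise norm} on $X$ we mean a family of seminorms $|\phi(z)|_X$ on the stalks $\Ok_{X,z}$, Borel measurable in $z$ for $\phi\in\Ok(X)$, such that
\begin{equation}\label{pointwise}
|\Phi(z)|_X\le \Phi^\sharp(z):=\sup_{U(z)}|\Phi|,\qquad \Phi\in\Ok(D).
\end{equation}
One can take $|\phi(z)|$, or a norm given by suitably normalized Noetherian operators. Let $\mu$ be a measure on $Z$ that is a Carleson measure for $A^p_r$, cf.\ Section~\ref{prel}, and put $\|\phi\|_X^p=\int_Z|\phi|^p_X\,d\mu$.

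\begin{thm}\label{thmB}
Let $X$ be any closed analytic subspace of $D$, with a pointwise norm and a Carleson measure as above. Assume that there is a constant $C$ such that each $\phi\in\Ok(X)$ that has finite norm and is supported on one connected component has an extension with $\|\Phi\|\le C\|\phi\|_X$. Then each $\phi\in\Ok(X)$ of finite norm has an extension with $\|\Phi\|\le C'\|\phi\|_X$.
\end{thm}

The components may be singular, non-reduced, and of different dimensions. The theorem does not decide when extension from a connected $X$ is possible; it says that assembling infinitely many components creates no further obstruction.

\smallskip
For sequences in the unit ball $\B$ the conditions can be put in the form that they have in the disc. Let $\psi_a$ be the involutive automorphism of $\B$ that interchanges $a$ and $0$, and let $\sigma$ be the normalized surface measure. For a discrete set $Z\subset\B$, $a\in Z$, and $0<t<1$, let
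$$
m_p(a,t)=\inf_f\Big(\int_{\partial\B}|f(tx)|^pd\sigma(x)\Big)^{1/p},
$$
where $f$ runs over the polynomials with $f(0)=1$ that vanish on the finite set $\psi_a(Z)\cap\{0<|z|<t\}$. Define
$$
\mathcal D_p(Z)=\limsup_{t\to1}\ \sup_{a\in Z}\frac{\log m_p(a,t)}{\log\frac1{1-t}} .
$$

\begin{thm}\label{thmC}
A discrete set $Z\subset\B$ is interpolating for $H^p$ if and only if $\sup_{a,t}m_p(a,t)<\infty$. If $r>-1$, it is interpolating for $A^p_r$ if and only if it is separated in the Bergman metric and
$$
\mathcal D_p(Z)<\frac{1+r}{p}.
$$
\end{thm}

For $N=1$ these are the conditions of Carleson and Seip, see Example~\ref{exdisc}.

\smallskip
For $p\le1$ one can simply add the extensions of the individual pieces, but for $p>1$ this sum need not converge. We therefore multiply each term by a factor that switches it off where about $K$ later terms are active. These factors are modelled on the ones in Jones' interpolation formula \cite{Jo}, cf.\ \cite{Be}. Ours are not holomorphic, but they vary slowly. Their gradients are $O(1/K)$, whereas H\"older's inequality for $K$ terms costs only $K^{1-1/p}$. Solving a $\dbar$-equation thus gives a holomorphic function that interpolates with an error $O(K^{-1/p})$, and the error is removed by iteration. This gain disappears for $p=\infty$, which we do not consider.

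Section~\ref{prel} contains preliminaries and Section~\ref{exsec} some examples. In Section~\ref{intsec} we estimate an integral formula, and in Section~\ref{gluesec} we carry out the construction just described. The three theorems are proved in the remaining sections.

\section{Carleson measures in strictly pseudoconvex domains}\label{prel}

For the standard facts in this section, see \cite{Fo,Ra,St,Ho}. We can choose $\rho$ smooth and strictly plurisubharmonic near $\overline D$, and functions $q_j(\zeta,z)$ that are smooth on $\overline D\times\overline D$ and holomorphic in $z$, with $q_j(\zeta,\zeta)=\partial\rho/\partial\zeta_j$, so that
$$
v(\zeta,z)=\delta(\zeta)+\sum_jq_j(\zeta,z)(\zeta_j-z_j)
$$
satisfies
$$
w(\zeta,z):=|v(\zeta,z)|\sim\delta(\zeta)+\delta(z)+|\zeta-z|^2+|\la\partial\rho(\zeta),\zeta-z\ra| .
$$
Then $w(\zeta,z)\sim w(z,\zeta)$ and $w(\zeta,z)\lesssim w(\zeta,\xi)+w(\xi,z)$. For $\zeta\in D$ the function
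$$
\kappa_\zeta(z)=\delta(\zeta)/v(\zeta,z)
$$
is holomorphic and non-vanishing, $|\kappa_\zeta|\lesssim1$, and $\kappa_\zeta(\zeta)=1$.

The metric $|\cdot|_z$ is equivalent to the K\"ahler metric $\omega=i\partial\dbar\log(1/\delta)$, whose volume form is $d\lambda\sim\delta^{-N-1}dV$. Forms are always measured in this metric, so $|\partial\rho|\lesssim\delta$ and $|dz_j|\lesssim\delta^{1/2}$. Since $\partial_zv=-\partial\rho(z)+O(|\zeta-z|)$ coefficientwise, we get
\begin{equation}\label{grad}
|\partial_z\log v(\zeta,z)|\lesssim\big(\delta(z)/w(\zeta,z)\big)^{1/2}.
\end{equation}
There is a $c_0>0$ such that $U^*(z)=\{|\zeta-z|_z<c_0\}$ is contained in $D$, and such that $\delta$, the metric, and all the functions $w(\xi,\cdot)$ vary by uniformly bounded factors on $U^*(z)$. The constant $c$ in the definition of $U(z)$ is taken much smaller than $c_0$.

The boundary is a space of homogeneous type, and its $w$-balls of radius $R\lesssim 1$ have surface measure $\sigma\sim R^N$. The shadow $Q_z$ of $z\in D$ is a boundary ball of radius $\sim\delta(z)$ on which $w(z,\cdot)\sim\delta(z)$. For $x\in\partial D$ let $T(x,R)=\{z\in D;\ w(x,z)<R\}$. We say that a positive measure $\nu$ on $D$ has \emph{order $t$} if $\nu(T(x,R))\lesssim R^t$ for all $x$ and $R$. A dyadic decomposition then gives
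\begin{equation}\label{FR}
\int w(\zeta,z)^{-t-b}d\nu(z)\lesssim\delta(\zeta)^{-b},\qquad b>0 .
\end{equation}
For $t>N$, a measure has order $t$ if and only if $\nu(U(z))\lesssim\delta(z)^t$. In particular, $\delta^td\lambda$ has order $t$.

A \emph{Carleson measure} is a measure of order $s$. For such a measure,
\begin{equation}\label{embed}
\int(\Phi^\sharp)^pd\nu\lesssim\|\Phi\|^p,\qquad\Phi\in A^p_r .
\end{equation}
For $r>-1$ this follows from the submean value inequality on $U^*(z)$. For $r=-1$ the same inequality reduces it to H\"ormander's embedding theorem \cite{Ho}, which is \eqref{embed} with $|\Phi|$ in place of $\Phi^\sharp$. In particular $\delta^s|\Phi|^p\lesssim\|\Phi\|^p$. Notice that the norm of $A^p_r$ is itself defined by Carleson measures: by $\delta^rdV$ if $r>-1$, and by the surface measures on $\{\delta=\epsilon\}$ if $r=-1$.

A sequence $S$ in $D$, with repetitions allowed, is a \emph{Carleson sequence} if $\sum_{a\in S}\delta(a)^s[a]$ is a Carleson measure, where $[a]$ is the unit mass at $a$. Implied constants may depend on $D$, on the exponents, and on the Carleson constants of the measures and sequences involved. They never depend on the number of points in a sequence.

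The next lemma is a standard balayage estimate, cf.\ \cite{AB}.

\begin{lma}\label{bal}
If $\tau$ and $\nu$ are Carleson measures and $1<q<\infty$, then
$$
I_\tau g(z)=\int|\kappa_\zeta(z)|^{s+1}\delta(\zeta)^{-s}g(\zeta)\,d\tau(\zeta)
$$
defines a bounded operator $L^q(\tau)\to L^q(\nu)$.
\end{lma}

\begin{proof}
The kernel is $k=\delta(\zeta)w(\zeta,z)^{-s-1}$. If $s>N$ and $\epsilon>0$ is small, then $\delta^{1-\epsilon}\tau$ and $\delta^{-\epsilon}\nu$ have orders $s+1-\epsilon$ and $s-\epsilon$. By \eqref{FR},
$$
\int k\,\delta(\zeta)^{-\epsilon}d\tau(\zeta)\lesssim\delta(z)^{-\epsilon},\qquad
\int k\,\delta(z)^{-\epsilon}d\nu(z)\lesssim\delta(\zeta)^{-\epsilon},
$$
and Schur's test applies.

If $s=N$, let $\Po(z,x)=\delta(z)w(z,x)^{-N-1}$ for $x\in\partial D$. The integral $\Po g(z)$ is dominated by the Hardy--Littlewood maximal function $Mg$ at each point of $Q_z$. Hence $\Po$ maps $L^t(\sigma)$ into $L^t$ of any Carleson measure for $1<t<\infty$, \cite{Ho}. Since $w(\zeta,x)\lesssim w(\zeta,z)$ for $x\in Q_z$, we have $k\lesssim\int\Po(\zeta,x)\Po(z,x)\,d\sigma(x)$. Thus $I_\tau$ is dominated by the composition of $\Po^*\colon L^q(\tau)\to L^q(\sigma)$ and $\Po\colon L^q(\sigma)\to L^q(\nu)$.
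\end{proof}

\begin{lma}\label{Wlemma}
Let $S$ be a Carleson sequence and let
$$
W(z)=\sum_{a\in S}|\kappa_a(z)|^{s+1}\big(\delta(z)/w(a,z)\big)^{1/2}.
$$
Then $W\lesssim1$, and $\tau=W\delta^sd\lambda$ is a Carleson measure.
\end{lma}

\begin{proof}
The measure $\sum\delta(a)^{s+1}[a]$ has order $s+1$, so $W\lesssim1$ by \eqref{FR}. This settles the case $s>N$. If $s=N$, the contribution of $a$ to $\tau$ is comparable to
$$
\delta(a)^{N+1}w(a,z)^{-N-3/2}\delta(z)^{-1/2}dV(z),
$$
and it has mass $\lesssim\delta(a)^N$ by \eqref{FR}. Hence the points in $T(x,CR)$ contribute $\lesssim R^N$ to $\tau(T(x,R))$. If $C$ is large, the remaining points with $w(x,a)\sim2^jR$ contribute
$$
\lesssim(2^jR)^{N+1}(2^jR)^{-N-3/2}R^{N+1/2}=2^{-j/2}R^N,
$$
and we can sum over $j\ge 0$.
\end{proof}

\section{Examples}\label{exsec}

\begin{ex}
Let $X$ have dimension zero. By the Hahn--Banach theorem, $|\phi(a)|_X$ is the supremum of $|L\phi(a)|$ over the Noetherian operators $L$ for $\J_a$ that have norm at most $1$ as functionals on $H^\infty(U(a))$. It is thus a scale invariant version of the norm used in \cite{And}. If $D=\B$ and $\J_a=\mathfrak m_a^{m+1}$ for a fixed $m$, then
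$$
|\phi(a)|_X\sim\sum_{|\gamma|\le m}|\partial^\gamma(\phi\circ\psi_a)(0)|,
$$
so Theorem~\ref{thmA} covers interpolation of jets.
\end{ex}

\begin{ex}
Let $X$ be a locally finite disjoint union of hyperplane sections $X_j$ of $\B$, as in \cite{Th2}, and let $\mu$ be $\delta^s$ times the invariant volume on $X$. Assume that $\mu$ is a Carleson measure. By Theorem~\ref{thmB}, the trace of $A^p_r$ on $X$ is $\Ok(X)\cap L^p(\mu)$ if and only if the functions in $\Ok(X_j)\cap L^p(\mu)$ have extensions that vanish on the other hyperplanes, with an estimate independent of $j$.
\end{ex}

\begin{ex}\label{exdisc}
Let $z_0=0,z_1,\ldots,z_n$ be the points of $\psi_a(Z)$ in $t\B$. For $p=2$ the extremal problem is solved by the Szeg\H{o} kernel of $t\B$, and
$$
m_2(a,t)^2=\frac{\det(G_{jk})_{j,k=1}^n}{\det(G_{jk})_{j,k=0}^n},\qquad
G_{jk}=\big(1-z_j\cdot\bar z_k/t^2\big)^{-N}.
$$
If $N=1$, a Blaschke product is extremal for every $p$, and $m_p(a,t)=\prod_{j\ge1}t/|z_j|$. Boundedness of $m_p$ is then Carleson's condition. For separated $Z$, the number $\mathcal D_p(Z)$ is Seip's upper density, with the supremum taken over the points of $Z$.
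\end{ex}

\section{An integral formula}\label{intsec}

From now on we fix an integer $\beta\ge2s+2$ and put $\alpha=2\beta$. We use a weighted formula of the type introduced in \cite{BA}, in the formalism of \cite{Aint}.

\begin{lma}\label{kopp}
There is a kernel $P(\zeta,z)$, holomorphic in $z$, with $|P(\zeta,z)|\lesssim|\kappa_\zeta(z)|^\alpha$, such that $PF(z)=\int P(\zeta,z)F(\zeta)\,d\lambda(\zeta)$ satisfies
\begin{equation}\label{koppest}
|F(z)-PF(z)|\lesssim\sup_{U(z)}|\dbar F|+\int_D|\kappa_\zeta(z)|^\alpha|\dbar F(\zeta)|\,d\lambda(\zeta)
\end{equation}
whenever $F$ is smooth in $D$ and $\delta^s(|F|+|\dbar F|)$ is bounded. In particular, $P\Phi=\Phi$ for $\Phi\in A^p_r$.
\end{lma}

\begin{proof}
Fix $z$. Let $\iota$ be contraction with $2\pi i\sum(\zeta_j-z_j)\partial/\partial\zeta_j$, let $\nabla=\iota-\dbar$, and let $q=(2\pi i)^{-1}\sum q_jd\zeta_j$. The form
$$
g=\big(1+\nabla(q/\delta)\big)^{-\alpha}=\sum_{k=0}^Nc_k\,\kappa_\zeta(z)^{\alpha+k}\big(\dbar(q/\delta)\big)^k
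$$
is holomorphic in $z$, satisfies $\nabla g=0$, and has scalar term $1$ at $\zeta=z$. In the metric at $\zeta$ we have $|q|\lesssim(\delta w)^{1/2}$ and $|\dbar q|\lesssim\delta$. Therefore $|\dbar(q/\delta)|\lesssim(w/\delta)^{1/2}$ and $|g|\lesssim|\kappa_\zeta(z)|^\alpha$. We let $P\,d\lambda$ be the top degree term of $g$.

Let $\omega_{j\bar k}$ be the coefficients of $\omega$, and put
$$
b=\sum\omega_{j\bar k}(\zeta)(\bar\zeta_k-\bar z_k)d\zeta_j,\qquad
B=\sum_{k=1}^N\frac{b\wedge(\dbar b)^{k-1}}{(\iota b)^k}.
$$
This is a Cauchy--Fantappi\`e form, so $\nabla B=1-[z]$ as currents, \cite{Aint}. For $F$ with compact support, Stokes' theorem gives
\begin{equation}\label{stokes}
F(z)-PF(z)=\pm\int\dbar F\wedge g\wedge B .
\end{equation}
At a given point $\zeta$, choose affine coordinates in which $|\cdot|_\zeta$ is the Euclidean norm. In these coordinates the derivatives of $\log\delta$ at $\zeta$ of order one, two and three are uniformly bounded. With $R=|\zeta-z|_\zeta$ we thus have $|b|\sim R$, $|\iota b|\sim R^2$, and $|\dbar b|\lesssim1+R$. Hence $|B|\lesssim1+R^{1-2N}$. This is bounded for $\zeta\notin U(z)$, and its $\lambda$-integral over $U(z)$ is bounded, so \eqref{koppest} follows from \eqref{stokes}.

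For general $F$ we cut off where $\delta\sim\epsilon$. For fixed $z$ the extra term in \eqref{stokes} is $O(\epsilon^{\alpha-s-N})$, so it tends to $0$.
\end{proof}

\section{Adding localized functions}\label{gluesec}

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $a_1,\ldots,a_n$ be a finite Carleson sequence, ordered so that $\delta(a_1)\ge\cdots\ge\delta(a_n)$. For $K\ge1$ put
$$
\Lambda_i=\sum_{l\ge i}|\kappa_{a_l}|^\beta,\qquad\chi_i=\chi(\Lambda_i/K).
$$
Given $h_i\in A^p_r$, we write $\|h\|^p=\sum\|h_i\|^p$ and
$$
f_i=\kappa_{a_i}^\beta h_i,\qquad F=\sum_i\chi_if_i,\qquad\Phi=PF .
$$
Thus $\Phi$ is holomorphic and depends linearly on $h$. We compare it, near each point $z$, with the holomorphic function obtained by freezing the factors $\chi_i$ at $z$:
$$
e(z)=\sup_{\zeta\in U(z)}\Big|\Phi(\zeta)-\sum_i\chi_i(z)f_i(\zeta)\Big| .
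$$

\begin{prop}\label{glue}
For each Carleson measure $\nu$ we have, with constants independent of $K$ and $n$,
$$
\|e\|_{L^p(\nu)}\lesssim K^{-1/p}\|h\|,\qquad\|\Phi\|\lesssim K^{1-1/p}\|h\| .
$$
\end{prop}

\begin{proof}
The function $H=(\sum|h_i|^p)^{1/p}$ is plurisubharmonic. For fixed $\zeta$ and $t>0$, the indices $i$ with $\Lambda_i(\zeta)\le t$ form a final segment, so the sum of $|\kappa_{a_i}(\zeta)|^\beta$ over these indices is at most $t$. Since $|\kappa_{a_i}|\lesssim1$, H\"older's inequality gives
\begin{equation}\label{jones}
\sum_{\Lambda_i(\zeta)\le t}|f_i(\zeta)|\lesssim t^{1-1/p}H(\zeta).
\end{equation}
Let $W$ and $\tau$ be as in Lemma~\ref{Wlemma} for the sequence $a_i$. By \eqref{grad}, $|d\chi_i|\lesssim W/K$. Moreover, $\chi_i$ and $d\chi_i$ vanish unless $\Lambda_i\le2K$. From \eqref{jones} we get
\begin{equation}\label{Fest}
|F|\lesssim K^{1-1/p}H,\qquad|\dbar F|\lesssim K^{-1/p}WH .
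\end{equation}
If $\zeta\in U(z)$, then $\Lambda_i(\zeta)\sim\Lambda_i(z)$. Thus $\chi_i(\zeta)-\chi_i(z)$ vanishes unless $\Lambda_i(\zeta)\lesssim K$, and it is always $O(W(\zeta)/K)$. By \eqref{jones} again,
\begin{equation}\label{freeze}
\Big|F(\zeta)-\sum_i\chi_i(z)f_i(\zeta)\Big|\lesssim K^{-1/p}W(\zeta)H(\zeta).
\end{equation}
The functions $W$ and $I_\tau H$ vary by bounded factors on $U^*(z)$. By the submean value inequality, for $|\xi-z|_z<c_0/2$,
$$
W(\xi)H(\xi)\lesssim\int_{U^*(z)}WH\,d\lambda\lesssim I_\tau H(z).
$$
It now follows from \eqref{koppest}, \eqref{Fest} and \eqref{freeze} that $e\lesssim K^{-1/p}I_\tau H$. By Lemmas~\ref{bal} and~\ref{Wlemma} and \eqref{embed},
$$
\int(I_\tau H)^pd\nu\lesssim\sum_i\int|h_i|^pd\tau\lesssim\|h\|^p,
$$
which is the first estimate. Since $|\Phi|\le|F|+e$, the second one follows by taking for $\nu$ the measures that define the norm of $A^p_r$.
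\end{proof}

We also need to know that $\chi_i=1$ on most of the set where $f_i$ lives.

\begin{lma}\label{tail}
We have $\Lambda_i(a_i)\lesssim1$ and, for each Carleson measure $\nu$,
$$
\int_{\{\chi_i\ne1\}}|\kappa_{a_i}|^\beta d\nu\lesssim K^{-1}\delta(a_i)^s .
$$
\end{lma}

\begin{proof}
Let $a=a_i$ and $b=a_l$ with $l\ge i$, so that $\delta(b)\le\delta(a)$. Then $|\kappa_b(a)|^\beta\lesssim\delta(b)^s\delta(a)w(a,b)^{-s-1}$, and the first statement follows from \eqref{FR}. Furthermore,
$$
w(a,b)\lesssim w(a,z)+w(b,z)\lesssim w(a,z)w(b,z)/\delta(b),
$$
that is, $|\kappa_a\kappa_b|\lesssim|\kappa_a(b)|$. Hence $|\kappa_a\kappa_b|^\beta\lesssim|\kappa_a(b)|^{s+1}|\kappa_b|^{s+1}$. Two applications of \eqref{FR} give
$$
\int|\kappa_a|^\beta\Lambda_i\,d\nu\lesssim\sum_b|\kappa_a(b)|^{s+1}\delta(b)^s\lesssim\delta(a)^s .
$$
The second statement follows, since $\Lambda_i>K$ where $\chi_i\ne1$.
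\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{proofA}

We first show that (i) forces $Z$ to be a Carleson sequence. For Hardy spaces in the ball this goes back to Thomas \cite{Th}, cf.\ \cite{Am}.

\begin{lma}\label{necessary}
If {\rm(i)} holds, then $Z$ is separated in the metric $\omega$, and it is a Carleson sequence.
\end{lma}

\begin{proof}
For $a\in Z$ there is an $f$ with $f(a)=1$, $f=0$ on $Z\setminus\{a\}$, and $\|f\|^p\lesssim\delta(a)^s$. Then
\begin{equation}\label{fbound}
|f|^p\lesssim(\delta(a)/\delta)^s .
\end{equation}
By Cauchy's estimates on $U^*(a)$ it follows that $Z$ is separated. Thus the sets $U'(b)=\{|z-b|_b<c'\}$, $b\in Z$, are disjoint for some $c'>0$. This is enough if $s>N$.

Let $s=N$. We claim that, for some $m$ independent of $a$,
\begin{equation}\label{blaschke}
\sum_{b\in Z}\delta(b)^N|\kappa_a(b)|^m\lesssim\delta(a)^N .
\end{equation}
Assume this for the moment. Among the points of $Z\cap T(x,R)$ select, in order of decreasing $\delta$, a maximal family with disjoint shadows. Each $b\in Z\cap T(x,R)$ satisfies $w(a,b)\lesssim\delta(a)$ for some selected $a$, and the shadows lie in a ball of radius $\lesssim R$. Hence \eqref{blaschke} gives $\sum_{b\in T(x,R)}\delta(b)^N\lesssim R^N$, as required.

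We prove \eqref{blaschke} by a localized Jensen inequality. Let $\Delta$ be the trace of $i\partial\dbar$ with respect to $\omega$. It is symmetric with respect to $d\lambda$, and
$$
\Delta\log\delta=-N,\qquad 1\ge|\partial\log\delta|_\omega^2=1+O(\delta).
$$
Put $\eta=(\delta/w(a,\cdot))^{1/2}$. Since $\log|\kappa_a|$ is pluriharmonic, \eqref{grad} gives, for fixed real $t$ and $m$,
$$
\Delta(\delta^t|\kappa_a|^m)=\delta^t|\kappa_a|^m\big(t(t-N)+O(\eta)\big).
$$
Let $G=\delta^N|\kappa_a|^m(1+\eta^{1/2})$. Using the last formula for $t=N$ and $t=N+1/4$, we find $\eta_0>0$, depending on $m$, such that
$$
\Delta G\ge-C\,1_\Gamma G,\qquad\Gamma=\{\eta\ge\eta_0\}.
$$
The function $G_\epsilon=\max(G-\epsilon\delta^{1/2},0)$ has compact support. Since $\Delta\delta^{1/2}\le0$, it satisfies $\Delta G_\epsilon\ge-C1_\Gamma G$ as a distribution. We test this against the positive function $u=|f|^p-p\log|f|$, first reg\-u\-larized by adding a small constant to $|f|^2$. Letting this constant and then $\epsilon$ tend to $0$, we get
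\begin{equation}\label{jensen}
p\int G\,\Delta\log|f|\,d\lambda\le\int G\,\Delta|f|^p\,d\lambda+C\int_\Gamma uG\,d\lambda .
\end{equation}
If $b\in Z\setminus\{a\}$, then $\Delta\log|f|\,d\lambda$ has mass $\gtrsim1$ in $U'(b)$, by Lelong's lower bound for the area of a hypersurface. It is therefore enough to bound the right hand side of \eqref{jensen} by a constant times $\delta(a)^N$.

For the first term we use that $G\lesssim\delta^N$. The Laplacian of $\delta^N(1-\chi(\delta/\epsilon))$ is $O(\delta^{N+1})$, except where $\delta\sim\epsilon$, and there it is $O(\delta^N)$. Integrating by parts and letting $\epsilon\to0$, we obtain
$$
\int\delta^N\Delta|f|^pd\lambda\lesssim\int_D|f|^pdV+\sup_\epsilon\frac1\epsilon\int_{\delta\sim\epsilon}|f|^pdV\lesssim\delta(a)^N .
$$

For the second term, split $\Gamma$ into the sets $\Gamma_j$, $j\ge0$, where $w(a,\cdot)\sim2^j\delta(a)$. Choose points $z_j$, with $z_0=a$, such that $\delta(z_j)\sim w(a,z_j)\sim2^j\delta(a)$. The $\omega$-distance from $z_j$ to $z_{j+1}$ is bounded independently of $m$, and $\Gamma_j$ lies in an $\omega$-ball around $z_j$ whose radius depends only on $m$. By \eqref{fbound}, $\log|f|$ is uniformly bounded above on balls of any fixed radius around the $z_j$. The submean value inequality, applied along chains of sets $U(z)$, therefore gives
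$$
\int_{B(z_j,R)}\big|\log|f|\big|\,d\lambda\le C_R\Big(1+\int_{U(z_j)}\big|\log|f|\big|\,d\lambda\Big)
$$
for these balls $B(z_j,R)$. The integral over $U(a)$ is bounded, since $f(a)=1$. By induction, $\int_{\Gamma_j}u\,d\lambda\le C_mC_1^j$, where $C_1$ does not depend on $m$. On $\Gamma_j$ we have $G\le C_m 2^{j(N-m)}\delta(a)^N$. If we choose $m$ with $2^{m-N}>2C_1$, we can sum over $j$, and \eqref{blaschke} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Clearly (iii) implies (ii). If (ii) holds, then the map that takes $\phi$ to the class of its extensions in $A^p_r/\{\Phi;\ \Phi|_X=0\}$ has closed graph, and (i) follows.

Assume (i). The restriction is bounded by Lemma~\ref{necessary} and \eqref{embed}. Each element of norm $1$ in $\Ok_{X,a}$ has a representative that is uniformly bounded on $U^*(a)$. It is therefore within distance $1/2$ of a polynomial of degree at most $d$, where $d$ does not depend on $a$. Hence these polynomials span $\Ok_{X,a}$, and $\dim\Ok_{X,a}$ is bounded. Applying (i) to an Auerbach basis, we get linear maps $E_a\colon\Ok_{X,a}\to A^p_r$ such that $E_a\phi$ equals $\phi$ at $a$, vanishes on the rest of $X$, and satisfies $\|E_a\phi\|^p\lesssim\delta(a)^s|\phi(a)|_X^p$.

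Let $X'$ be the part of $X$ over finitely many points $a_1,\ldots,a_n$, ordered as in Section~\ref{gluesec}. For $\phi\in\Ok(X')$ put $h_i=E_{a_i}(\kappa_{a_i}^{-\beta}\phi)$, so that $\|h\|\lesssim\|\phi\|_{X'}$. Let $A\phi$ be the function $\Phi$ in Proposition~\ref{glue}. If $K$ is large, then $\chi_l(a_l)=1$ by Lemma~\ref{tail}, and so $\sum_i\chi_i(a_l)f_i$ represents $\phi$ at $a_l$. Thus $|(A\phi-\phi)(a_l)|_X\le e(a_l)$, and
$$
\|A\phi-\phi\|_{X'}\lesssim K^{-1/p}\|\phi\|_{X'} .
$$
Fix $K$, independent of $X'$, so that the right hand side, including its constant, is at most $\|\phi\|_{X'}/2$. If $\mathcal R$ denotes restriction to $X'$, then $A(\mathcal RA)^{-1}$ is a linear extension operator from $X'$ whose norm is bounded independently of $X'$.

Finally let $X'$ increase to $X$. By Montel's theorem and a diagonal argument, a subsequence of these operators converges, locally uniformly in $D$, on each finitely supported $\phi$. The limit extends by continuity to a bounded linear extension operator from $X$.
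\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{proofB}

A function on a component of positive dimension is not localized near a point, so we must first decompose it. For $r>-1$ the following lemma is a simple form of the decomposition in \cite{CR}. For $r=-1$ it is of Calder\'on--Zygmund type.

\begin{lma}\label{atoms}
Each $\Phi\in A^p_r$ is a locally uniformly convergent sum
$$
\Phi=\sum_{a\in S}c_a\kappa_a^\beta h_a,\qquad c_a\ge0,\qquad\sum_{a\in S}\delta(a)^sc_a^p\lesssim\|\Phi\|^p,
$$
where $S$ is a Carleson sequence and the $h_a$ are holomorphic functions such that
\begin{equation}\label{atomest}
\int(h_a^\sharp)^qd\nu\lesssim\delta(a)^s
\end{equation}
for each Carleson measure $\nu$ and $1<q<\infty$. All constants, including the Carleson constant of $S$, are independent of $\Phi$.
\end{lma}

\begin{proof}
We may assume that $\Phi\neq0$. We choose a partition of unity $\gamma_a$, $a\in S$, and numbers $c_a$, and define $h_a$ by $c_a\kappa_a^\beta h_a=P(\gamma_a\Phi)$. The sum then converges to $P\Phi=\Phi$.

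If $r>-1$, take a separated sequence $S$ such that the $U(a)$ cover $D$. Let $\gamma_a$ have support in $U(a)$ and put $c_a=\Phi^\sharp(a)$. Then $|h_a|\lesssim|\kappa_a|^\beta$, and the estimates follow from \eqref{FR} and \eqref{embed}.

If $r=-1$, let $M$ be the maximal function of the boundary values of $|\Phi|$. The pointwise estimate for $H^1$, applied to $\kappa_z^{N+1}\Phi$, gives $|\Phi(z)|\lesssim\Po|\Phi|(z)$. Hence $|\Phi(z)|\lesssim M(x)$ whenever $w(z,x)\lesssim\delta(z)$.

Take a system of dyadic cubes on $\partial D$, \cite{Ch}, and select cubes as follows. We start with $\partial D$. Inside a selected cube $Q$ we select the maximal cubes $Q'$ with $\inf_{Q'}M>L\inf_QM$. If $L$ is large, these cover at most half of $Q$, by the weak type inequality. Thus the selected cubes have disjoint subsets of at least half their measure. To each selected $Q$ we associate a point $a$ over $Q$, with $\delta(a)$ comparable to the size of $Q$, and the number $c_a=C\inf_QM$. These points form a Carleson sequence $S$, and
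$$
\sum\delta(a)^Nc_a^p\lesssim\int M^pd\sigma\lesssim\|\Phi\|^p .
$$
Given $z\in D$, consider the smallest selected cube that contains a cube of size $\sim\delta(z)$ under $z$. For its point $a$, and suitable constants $C$ and $C_0$,
\begin{equation}\label{cover}
w(a,z)\le C_0\delta(a),\qquad|\Phi(z)|\le c_a .
\end{equation}
Choose a total order on $S$ in which $c_a$ is non-decreasing, and put
$$
\theta_a=\chi\Big(\frac{w(a,\cdot)}{C_0\delta(a)}\Big),\qquad\gamma_a=\theta_a\prod_{b>a}(1-\theta_b).
$$
The family $\theta_a$ is locally finite. By \eqref{cover}, $\sum\gamma_a=1$, and $|\Phi|\le c_a$ on the support of $\gamma_a$. This support lies in $T_a=\{w(a,\cdot)\le2C_0\delta(a)\}$. With $W$ and $\tau$ as in Lemma~\ref{Wlemma}, \eqref{grad} gives $|\dbar(\gamma_a\Phi)|\lesssim c_aW1_{T_a}$. For $\zeta\in T_a$ we have $|\kappa_\zeta|\lesssim|\kappa_a|$. Hence \eqref{koppest} shows that
$$
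h_a^\sharp\lesssim1_{T_a'}+I_\tau1_{T_a},
$$
where $T_a'$ is defined like $T_a$ with a larger constant. Now \eqref{atomest} follows from Lemma~\ref{bal}.
\end{proof}

\begin{lma}\label{sum}
In the situation of Lemma~\ref{atoms}, let $\nu$ be a Carleson measure and $S'\subset S$. For $a\in S'$ let $E_a$ be Borel sets with $\int_{E_a}|\kappa_a|^\beta d\nu\le\epsilon\delta(a)^s$. Then
$$
\Big\|\sum_{a\in S'}c_a|\kappa_a|^\beta h_a^\sharp1_{E_a}\Big\|_{L^p(\nu)}^p\lesssim\epsilon^{1/4}\sum_{a\in S'}\delta(a)^sc_a^p .
$$
\end{lma}

\begin{proof}
Let $q=2p$, and let primes denote dual exponents. By \eqref{atomest} and the Cauchy--Schwarz inequality, $\int_{E_a}|\kappa_a|^\beta(h_a^\sharp)^qd\nu\lesssim\epsilon^{1/2}\delta(a)^s$. For $g\ge0$ in $L^{p'}(\nu)$ we therefore have
$$
\int_{E_a}|\kappa_a|^\beta h_a^\sharp g\,d\nu\lesssim\epsilon^{1/(4p)}\delta(a)^sg_a^{1/q'},\qquad
g_a=\delta(a)^{-s}\int|\kappa_a|^{s+1}g^{q'}d\nu .
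$$
Since $p'/q'>1$, the adjoint form of Lemma~\ref{bal}, with $\tau=\sum\delta(a)^s[a]$, gives $\sum\delta(a)^sg_a^{p'/q'}\lesssim\int g^{p'}d\nu$. The lemma follows by H\"older's inequality and duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
It is enough to find, for each $\phi$ with $\|\phi\|_X=1$, a function $\Phi$ with
\begin{equation}\label{half}
\|\Phi\|\lesssim1,\qquad\|\Phi-\phi\|_X\le1/2 .
\end{equation}
Indeed, iteration and \eqref{embed} then give $\Phi$ with $\|\Phi-\phi\|_X=0$, and by the hypothesis a function of norm $0$ vanishes on each component.

Let $X_j$ be the components of $X$ and let $\mu_j$ be the restriction of $\mu$ to $X_j$. By hypothesis, $\phi=\Phi_j$ on $X_j$, where $\sum\|\Phi_j\|^p\lesssim1$. We decompose each $\Phi_j$ by Lemma~\ref{atoms}. After an arbitrarily small change of $\phi$ we may assume that only finitely many $\Phi_j$ are non-zero. By Lemma~\ref{sum} with $E_a=D$, we may also assume that their expansions are finite. Thus
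$$
\phi=\sum_{a\in S_j}c_{j,a}\kappa_a^\beta h_{j,a}\ \text{ on }X_j,\qquad
\sum_j\sum_{a\in S_j}\delta(a)^sc_{j,a}^p\lesssim1 .
$$
Let $\epsilon>0$. We call the pair $(j,a)$ \emph{heavy} if $\int|\kappa_a|^\beta d\mu_j>\epsilon\delta(a)^s$, and \emph{light} otherwise. Constants $C_\epsilon$ below depend on $\epsilon$ but not on $\phi$ or $K$.

We claim that the points of all the heavy pairs together form a Carleson sequence with constant $C_\epsilon$. Let $V_a=\{w(a,\cdot)\le L\delta(a)\}$. By \eqref{FR}, the $\mu$-integral of $|\kappa_a|^\beta$ outside $V_a$ is $\lesssim\delta(a)^s/L$. For a suitable $L=L(\epsilon)$ we thus have $\mu_j(V_a)\gtrsim\epsilon\delta(a)^s$ for each heavy pair. Fix $j$ and $T(x,R)$. Among the heavy $a\in S_j\cap T(x,R)$ select, in order of decreasing $\delta$, a maximal family with disjoint sets $V_a$. Each heavy $b\in S_j\cap T(x,R)$ satisfies $w(a,b)\lesssim L\delta(a)$ for some selected $a$. Since $S_j$ is a Carleson sequence,
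$$
\sum_{b\in S_j\cap T(x,R)\ {\rm heavy}}\delta(b)^s\lesssim L^s\sum_{a\ {\rm selected}}\delta(a)^s\le C_\epsilon\,\mu_j\big(T(x,CLR)\big).
$$
Summing over $j$ proves the claim, since $\sum\mu_j=\mu$ is a Carleson measure.

For each heavy pair, the hypothesis, \eqref{pointwise} and \eqref{atomest} give a function $\tilde h_{j,a}$ that equals $h_{j,a}$ on $X_j$, vanishes on the other components, and satisfies $\|\tilde h_{j,a}\|^p\lesssim\delta(a)^s$. We apply Proposition~\ref{glue} to the heavy points and the functions $c_{j,a}\tilde h_{j,a}$. This gives cut-off functions $\chi_{j,a}$ and a holomorphic function $\Phi$ with $\|\Phi\|\le C_\epsilon K$. For $z\in X_j$, \eqref{pointwise} yields
$$
|(\Phi-\phi)(z)|_X\lesssim e(z)
+\sum_{\substack{a\in S_j\\ {\rm light}}}c_{j,a}|\kappa_a(z)|^\beta h_{j,a}^\sharp(z)
+\sum_{\substack{a\in S_j\\ {\rm heavy}}}\big(1-\chi_{j,a}(z)\big)c_{j,a}|\kappa_a(z)|^\beta h_{j,a}^\sharp(z).
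$$
We estimate the two sums in $L^p(\mu_j)$ by Lemma~\ref{sum}. In the first one we take $E_a=D$. In the second one we take $E_a=\{\chi_{j,a}\ne1\}$ and use Lemma~\ref{tail}. Summing over $j$, and using Proposition~\ref{glue} with $\nu=\mu$ for the term $e$, we get
$$
\|\Phi-\phi\|_X^p\lesssim C_\epsilon K^{-1}+\epsilon^{1/4}+C_\epsilon K^{-1/4}.
$$
Choosing first $\epsilon$ and then $K$, we obtain \eqref{half}.
\end{proof}

\section{Proof of Theorem~\ref{thmC}}\label{proofC}

In the ball we take $\delta=1-|z|^2$ and $v=1-\bar\zeta\cdot z$. Then $\omega$ is invariant under automorphisms, and, see \cite{Ru},
\begin{equation}\label{mobius}
\delta\circ\psi_a=\frac{\delta(a)\,\delta}{|1-\bar a\cdot z|^2},\qquad\kappa_a\circ\psi_a=1-\bar a\cdot z .
\end{equation}
The map $f\mapsto(1-\bar a\cdot z)^{-2s/p}f\circ\psi_a$ multiplies the norm of $A^p_r$ by $\delta(a)^{-s/p}$. Thus condition (i) in Theorem~\ref{thmA} means that there are functions $g_a$, $a\in Z$, such that
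\begin{equation}\label{invariant}
g_a(0)=1,\qquad g_a=0\ \text{ on }\psi_a(Z)\setminus\{0\},\qquad\|g_a\|\lesssim1 .
\end{equation}
The number $m_p(a,t)$ is unchanged if we allow all $f\in\Ok(\B)$ in its definition, since only finitely many conditions are imposed. By Montel's theorem, \eqref{invariant} for $r=-1$ is therefore equivalent to the boundedness of $m_p$. This proves the first statement. From now on $r>-1$, and $\mu=\sum_{a\in Z}\delta(a)^s[a]$.

\smallskip
Assume that $Z$ is interpolating for $A^p_r$. It is separated by Lemma~\ref{necessary}. Consider the operators
$$
\mathcal R_\epsilon\colon L^p(\delta^rdV)\to L^p(\mu),\qquad\mathcal R_\epsilon g=\delta^{-\epsilon}P(\delta^\epsilon g)\big|_Z .
$$
For a small fixed $\epsilon_0$ and $0\le\epsilon\le\epsilon_0/2$ we have $|x^\epsilon-1|\lesssim\epsilon(x^{\epsilon_0}+x^{-\epsilon_0})$ for all $x>0$. Lemma~\ref{bal}, with $s\pm p\epsilon_0$ in place of $s$, therefore gives $\|\mathcal R_\epsilon-\mathcal R_0\|\lesssim\epsilon$. Since $\mathcal R_0$ is surjective, so is $\mathcal R_\epsilon$ for small $\epsilon>0$. Hence $Z$ is interpolating for $A^p_{r'}$, where $r'=r-p\epsilon$, and \eqref{invariant} holds in that space. Since the integral means of $g_a$ are increasing, $m_p(a,t)^p\lesssim(1-t)^{-1-r'}$. Thus $\mathcal D_p(Z)\le(1+r')/p<(1+r)/p$.

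\smallskip
Conversely, assume that $Z$ is separated and that $p\mathcal D_p(Z)<1+r-2\epsilon$, where $0<\epsilon<p-1$. For $t$ close to $1$ there are polynomials $g_a$, as in the definition of $m_p(a,t)$, with
$$
\int|g_a(tx)|^pd\sigma(x)\le(1-t)^{-1-r+2\epsilon}.
$$
Let $\theta=1-\chi\big(\delta/(L(1-t))\big)$, where $L$ is a large constant independent of $t$. For finitely supported $\phi$ the function
$$
F=\sum_{a\in Z}\phi(a)\,\kappa_a^\beta\,(\theta g_a)\circ\psi_a
$$
is smooth, has compact support, and equals $\phi$ on $Z$. Put $Y(z)=\sup_{U^*(z)}|\dbar F|$. Then
$$
Y\lesssim\sum_a|\phi(a)|\,|\kappa_a|^\beta\,Y_a\circ\psi_a,
$$
where $Y_a(z)$ is the supremum of $|g_a\dbar\theta|$ over an $\omega$-ball of fixed radius around $z$. If $L$ is large enough, a fixed $\omega$-neighborhood of the support of $Y_a$ lies in $t\B$, and $\delta\sim1-t$ there. By the submean value inequality,
$$
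\int Y_a^p\,\delta^{s-\epsilon}d\lambda\lesssim(1-t)^{1+r-\epsilon}\int|g_a(tx)|^pd\sigma(x)\le(1-t)^\epsilon .
$$
By \eqref{FR}, the sum $\sum_a|\kappa_a|^\beta(\delta/\delta(a))^{\epsilon/(p-1)}$ is bounded. H\"older's inequality, \eqref{mobius}, and the inequality $\beta\ge2s$ now give
\begin{align*}
\int Y^p\delta^sd\lambda
&\lesssim\sum_a|\phi(a)|^p\delta(a)^\epsilon\int|\kappa_a|^\beta(Y_a\circ\psi_a)^p\,\delta^{s-\epsilon}d\lambda\\
&\lesssim\sum_a|\phi(a)|^p\delta(a)^s\int Y_a^p\,\delta^{s-\epsilon}d\lambda
\lesssim(1-t)^\epsilon\|\phi\|^p_{L^p(\mu)} .
\end{align*}
With $\tau=\delta^sd\lambda$, \eqref{koppest} shows that $|F-PF|\lesssim I_\tau Y$. By Lemma~\ref{bal} we can therefore fix $t$ so that
$$
\|PF-\phi\|_{L^p(\mu)}\le\tfrac12\|\phi\|_{L^p(\mu)} .
$$
The same computation, with $|\theta g_a|$ in place of $Y_a$, bounds $F$ in $L^p(\tau)$ by $C_t\|\phi\|_{L^p(\mu)}$. Since $|PF|\lesssim I_\tau|F|$, the linear map $\phi\mapsto PF$ is bounded from $L^p(\mu)$ to $A^p_r$. By iteration, $Z$ is interpolating for $A^p_r$. \qed

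\end{document}
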